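\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\sM}{\mathsf M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fu}{\mathfrak u}
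\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Parallel Chern curvature]{On Hermitian manifolds whose Chern connection has parallel curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C55 (primary), 53C05, 53C35, 32M15 (secondary)}
\keywords{Chern connection, parallel curvature, Ambrose-Singer connection, Siegel domain, Inoue surface, Oeljeklaus-Toma manifold}

\begin{abstract}
We determine the structure of compact Hermitian manifolds with parallel Chern curvature, in every dimension and with no condition on the torsion. Up to a finite cover, such a manifold fibers over a locally Hermitian symmetric space with locally homogeneous fibers. In the balanced case the fibers have parallel torsion. Otherwise they are of an arithmetic type, which includes the Inoue surfaces $S_M$ and all Oeljeklaus-Toma manifolds.
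\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

By a classical theorem of \'E. Cartan, a Riemannian manifold is locally symmetric exactly when its curvature tensor is parallel. For metric connections with torsion, Ambrose and Singer \cite{AS} required the torsion to be parallel as well, and showed that such connections detect local homogeneity.

On a Hermitian manifold $(M^n,g)$ one has the Chern connection $\nabla$, with torsion $T$ and curvature $R$. Ni and Zheng \cite{NZ1} began the study of the condition $\nabla T=0$, $\nabla R=0$. They called the compact solutions {\em CAS manifolds} and classified them for $n\le 4$. In \cite{NZ2} they proved in all dimensions that the universal cover is the product of a Hermitian symmetric space and a complex Lie group with a left-invariant metric, and they presented this as a Hermitian version of Cartan's classification. The condition $\nabla T=0$ alone has since been studied as well, see \cite{Ni}. Here we take up Cartan's own condition: {\it which compact Hermitian manifolds have parallel Chern curvature?}

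\begin{definition}
A connected Hermitian manifold is {\em Chern locally symmetric}, or {\em CLS}, if $\nabla R=0$. Its {\em curvature kernel} is the bundle $\cK$ of all $X\in T^{1,0}M$ such that $R_{X\ov Y}=0$ for every $Y$.
\end{definition}

In the two classical cases the torsion takes care of itself. It vanishes if $g$ is K\"ahler, and it is parallel if $M$ is compact and $R=0$, by Boothby's theorem \cite{Boothby}. In general new geometry appears, already for $n=2$. The Inoue surfaces $S_M$ \cite{Inoue} are quotients of $\HH\times\C$, and Tricerri's metric \cite{Tricerri}
\begin{equation}\label{eq:Tricerri}
\kappa\,\frac{|dw|^2}{(\im w)^2}+(\im w)\,|d\zeta|^2,\qquad \kappa>0,
\end{equation}
is CLS. Every Oeljeklaus-Toma manifold \cite{OT} carries a CLS metric too, and there are compact CLS threefolds which are not even locally homogeneous (\S\ref{sec:examples}).

To describe the general case we need a family of models. Let $(\Omega,g_\Omega)$ be a bounded symmetric domain with an invariant K\"ahler metric. Let $G$ be a simply-connected complex Lie group, with Lie algebra $\fg$ and left Maurer-Cartan form $\vartheta$. Take a holomorphic $\fg$-valued $1$-form $a$ on $\Omega$, and a Hermitian metric $h$ with parallel curvature on the holomorphic bundle $\Omega\times\fg$. We put
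\[
M(\Omega,G,a,h)=\big(\Omega\times G,\ g_\Omega+|\vartheta+a|^2_h\big).
\]
Here and below any factor may be a point.

\begin{theorem}\label{thm:cover}
Let $(M^n,g)$ be a CLS manifold which is compact or, more generally, complete with bounded torsion. Then its universal cover is holomorphically isometric to $\Sigma_c\times M(\Omega,G,a,h)$, where $\Sigma_c$ is a Hermitian symmetric space of compact type. Conversely, every such product is CLS.
\end{theorem}

This contains the theorems of Boothby and of Ni-Zheng (see the end of \S\ref{sec:cover}). The bound on $T$ is needed even when $R=0$, by the examples in \cite{LWY}.

Compactness forces much more. An irreducible bounded symmetric domain can be realized as a Siegel domain $D_j$, a generalized upper half plane. It then carries a function $y_j$ which plays the role of $\im w$, and a real vector space $V_j$ of translations (see \S\ref{sec:prelim}). We write $n_j$ and $r_j$ for its dimension and rank. The main result of this article is the following.

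\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a compact CLS manifold. Then its universal cover is holomorphically isometric to
\[
Y\times M(\Omega_1\times D,\,G,\,a,\,h),
\]
where $Y$ is a Hermitian symmetric space, $\Omega_1$ is a bounded symmetric domain, $D=D_1\times\cdots\times D_s$ is a product of irreducible symmetric Siegel domains, and $G$ is unimodular. After passing to a finite cover of $M$, the following hold.
\begin{enumerate}
\item[(i)] $\pi_1(M)$ acts on $\Omega_1$ through a torsion-free cocompact lattice $\Lambda$, and $M\to\Lambda\backslash\Omega_1$ is a holomorphic fiber bundle. The fibers are locally homogeneous compact CLS manifolds, covered by $Y\times D\times G$.
\item[(ii)] The curvature of $h$ has no component along $\Omega_1$, and
\[
\det h=\mathrm{const}\cdot y_1^{\,n_1/r_1}\cdots y_s^{\,n_s/r_s}.
\]
\item[(iii)] $\pi_1(M)$ acts on each $D_j$ by affine maps, and the eigenvalues of their linear parts on $V_j$ are algebraic units.
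\end{enumerate}
\end{theorem}

The factor $D$ is the new feature. It is detected by the complex structure alone, as the first part of the next statement shows. Recall that $g$ is {\em Chern K\"ahler-like} if $R$ has the symmetries of a K\"ahler curvature tensor.

\begin{corollary}\label{cor:balanced}
Let $(M^n,g)$ be a compact CLS manifold.
\begin{enumerate}
\item[(a)] The following are equivalent: $D$ is a point; $g$ is balanced; $g$ is Chern K\"ahler-like; $M$ admits some balanced metric. In this case the fibers in Theorem \ref{thm:main} are CAS manifolds.
\item[(b)] If $M$ admits a K\"ahler metric, or if $\pi_1(M)$ is finite, then $g$ is K\"ahler and locally symmetric.
\item[(c)] If any one of the three Chern Ricci curvatures vanishes, then $R=0$.
\end{enumerate}
\end{corollary}

Part (c) extends, for compact manifolds, the Alekseevski\u{\i}-Kimel'fel'd type theorem of \cite{NZ2}. When the curvature kernel is a line, the arithmetic in Theorem \ref{thm:main}(iii) can be made explicit. This gives a characterization by curvature of the Oeljeklaus-Toma manifolds with one complex place.

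\begin{theorem}\label{thm:OT}
Let $(M^n,g)$ be a compact CLS manifold which is not balanced, and suppose that $\cK$ has rank one. Then the universal cover is the product of a Hermitian symmetric space $Y$ with $\HH^s\times\C$, where the latter has the metric
\[
\sum_{j=1}^s\kappa_j\frac{|dw_j|^2}{y_j^2}+y_1\cdots y_s\,|d\zeta|^2,\qquad y_j=\im w_j .
\]
If $Y$ is a point, then $M$ is finitely covered by an Oeljeklaus-Toma manifold of a number field with $s$ real places and one complex place.
\end{theorem}

\begin{corollary}\label{cor:low}
A non-K\"ahler compact CLS surface is finitely covered by an Inoue surface $S_M$ with the metric \eqref{eq:Tricerri}. A compact CLS threefold which is neither K\"ahler nor Chern flat satisfies one of the following.
\begin{enumerate}
\item It is balanced, and a finite cover is a holomorphic bundle with flat K\"ahler fibers over a locally Hermitian symmetric curve or surface of non-compact type.
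\item It is covered by the product of a $1$-dimensional complex space form with \eqref{eq:Tricerri}.
\item It is finitely covered by an Oeljeklaus-Toma manifold with two real places and one complex place.
\item It is covered by $\HH\times\C^2$ with the metric $\kappa y^{-2}|dw|^2+y^b|d\zeta_1|^2+y^{1-b}|d\zeta_2|^2$, where $y=\im w$ and $b\in\R$.
\end{enumerate}
\end{corollary}

For the Strominger (or Bismut) connection the answer is of a different kind.

\begin{theorem}\label{thm:Bismut}
If the Strominger connection of a compact Hermitian manifold has parallel curvature, then it also has parallel torsion.
\end{theorem}

These are therefore the Bismut-Ambrose-Singer manifolds studied in \cite{NZ2,BP}. We do not treat the other Gauduchon connections. Nor do we enumerate the possible fundamental groups in Theorem \ref{thm:main}, or decide which domains $D_j$ occur. Example \ref{ex:ball} shows that every complex ball does.

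Let us indicate what is borrowed. The use of the second Bianchi identity to place the image of $T$ in $\cK$, and the splitting criterion in Lemma \ref{lem:split}, come from \cite{NZ1}. Our treatment of the leaves of $\cK$ follows \cite{Boothby,Wang}. The analysis of the transverse isometry group is in the spirit of the theory of cocompact subgroups \cite{Witte}, and of Kourganoff's work on similarity structures \cite{Kourganoff}, where algebraic units arise for a similar reason.

The article is organized as follows. In \S\ref{sec:prelim} we collect known facts. In \S\ref{sec:cls} we study the foliation $\cK$, and in \S\ref{sec:cover} we prove Theorem \ref{thm:cover}. The key estimates on the isometry group are in \S\ref{sec:isom}. They lead to Theorem \ref{thm:main} and Corollary \ref{cor:balanced} in \S\ref{sec:main}. Examples, Theorem \ref{thm:OT} and Corollary \ref{cor:low} are in \S\ref{sec:examples}, and Theorem \ref{thm:Bismut} is proved in \S\ref{sec:Bismut}.

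\section{Bianchi identities and Siegel domains}\label{sec:prelim}

Write $T'M=T^{1,0}M$. For $(1,0)$ vectors one has $T(X,\ov Y)=0$ and $(R_{X\ov Y})^*=R_{Y\ov X}$. The Bianchi identities of the Chern connection give
\begin{align}
(\nabla_{\ov Y}T)(X,Z)&=R_{Z\ov Y}X-R_{X\ov Y}Z,\label{eq:B1}\\
(\nabla_XR)_{Y\ov Z}-(\nabla_YR)_{X\ov Z}&=-R_{T(X,Y)\ov Z}.\label{eq:B2}
\end{align}
Gauduchon's torsion $1$-form is $\eta(X)=-\tr T(X,\cdot)$. It satisfies $\partial\omega^{n-1}=-\eta\wedge\omega^{n-1}$, so $g$ is balanced if and only if $\eta=0$. For a $(1,0)$-form $\xi$ put $\dv\xi=\sum_i(\nabla_{\ov e_i}\xi)(e_i)$, where $e$ is a unitary frame. If $M$ is compact, Stokes' theorem gives
\begin{equation}\label{eq:div}
\int_M\dv\xi\;dV=\int_M\sum_i\xi_i\,\ov{\eta_i}\;dV .
\end{equation}

\begin{lemma}[\cite{NZ1}]\label{lem:split}
Let $M$ be complete and simply-connected. Let $\mathcal P\subset T'M$ be a parallel subbundle which is orthogonal to the image of $T$ and satisfies $T(\mathcal P,\cdot)=0$. Then $\mathcal P$ is tangent to a K\"ahler de Rham factor.
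\end{lemma}

Indeed, the difference between $\nabla$ and the Levi-Civita connection is linear in $\langle T(\cdot,\cdot),\cdot\rangle$, and this tensor vanishes as soon as one argument lies in $\mathcal P\oplus\ov{\mathcal P}$.

Next we recall some facts on bounded symmetric domains \cite{KW,Satake,FK}. Let $\Omega_j$ be irreducible, and let $\sS_j$ be the identity component of its automorphism group. Given an Iwasawa subgroup of $\sS_j$ (a maximal connected split solvable subgroup), one can realize $\Omega_j$ as a Siegel domain
\[
D_j=\{(w,v)\in (V_j\otimes\C)\times V_j'\ :\ \im w-\Phi(v,v)\in\mathcal C_j\}
\]
on which that subgroup acts by affine maps. Here $\mathcal C_j$ is the symmetric cone of a simple Euclidean Jordan algebra $V_j$ of rank $r_j$ with unit $e$, and $\Phi$ is a $\mathcal C_j$-positive Hermitian map on the complex vector space $V_j'$. Put $o=(\ii e,0)$ and
\[
y_j=\det\big(\im w-\Phi(v,v)\big),
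\]
where $\det$ is the Jordan determinant.

\smallskip
(S1) The affine maps in $\sS_j$ form a maximal parabolic subgroup $P_j=\sM_j\ltimes\sN_j$, with $\sM_j$ linear and reductive. The nilpotent group $\sN_j$ contains the real translations $w\mapsto w+b$, $b\in V_j$. It acts simply transitively on each level set of $\im w-\Phi(v,v)$, and it is abelian only if $V_j'=0$. The Iwasawa subgroup contains $\sN_j$ and the dilations $m_\lambda(w,v)=(\lambda w,\lambda^{1/2}v)$. The operator $\Ad m_\lambda$ is the identity on $\Lie\sM_j$. On $\fn_j=\Lie\sN_j$ it has eigenvalues $\lambda$, $\lambda^{1/2}$ and determinant $\lambda^{n_j}$. A positive character of $P_j$ is determined by its values on the dilations.

\smallskip
(S2) The group $P_j$ multiplies $y_j$ by constants, and $y_j\circ m_\lambda=\lambda^{r_j}y_j$. The Bergman kernel is a multiple of $y_j^{-p_j}$, where $p_j=(n_j+\dim V_j)/r_j$. So an invariant K\"ahler form is $-\kappa_j\ii\partial\ov\partial\log y_j$ with $\kappa_j>0$. Evaluating at $o$ one finds
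\begin{equation}\label{eq:logy}
-\Delta\log y_j=n_j/\kappa_j,\qquad |\partial\log y_j|^2=r_j/\kappa_j ,
\end{equation}
where $\Delta=\dv\partial$.

\smallskip
(S3) The cone $\ii\mathcal C_j\times\{0\}$ is totally geodesic. The transvections along its geodesics through $o$ lie in $\sM_j$ and include the dilations. Together with $\sN_j$ they generate a closed normal subgroup $Q_j\subset P_j$. It is transitive on $D_j$, and $P_j/Q_j$ is compact.

\smallskip
Finally we quote three results on Lie groups. In the first two, $\sS$ is a connected adjoint semisimple group without compact factors.

\smallskip
(G1) (Borel-Tits \cite[Prop.~9.3]{BT}.) A cocompact real algebraic subgroup of $\sS$ contains an Iwasawa subgroup.

\smallskip
(G2) (Borel density \cite[Ch.~V]{Rag}.) A closed, cocompact, unimodular subgroup of $\sS$ is Zariski dense. In particular its Lie algebra is an ideal.

\smallskip
(G3) (Mostow \cite{Mostow}; see \cite{Geng}.) Suppose that no compact Levi factor of a connected Lie group acts trivially on its radical. Then every lattice meets the nilradical in a lattice.

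\section{Chern locally symmetric manifolds}\label{sec:cls}

Throughout this section $M$ is a complete, simply-connected CLS manifold with bounded torsion. The bundles $\cK$ and $\cN=\cK^\perp$ are parallel, hence holomorphic. By \eqref{eq:B2},
\begin{equation}\label{eq:image}
T(X,Y)\in\cK\qquad\text{for all }X,Y\in T'M.
\end{equation}
In particular $\cK$ is integrable.

\begin{lemma}\label{lem:submersion}
There is a holomorphic Riemannian submersion $\pi:M\to\Sigma$ onto a simply-connected Hermitian symmetric space. It is a fiber bundle whose fibers are the leaves of $\cK$, and $d\pi$ identifies $\cN$ with $\pi^*T'\Sigma$ as a bundle with connection.
\end{lemma}

\begin{proof}
Let $\varphi^a$ be the coframe dual to a local unitary frame of $\cN$, extended by zero on $\cK$. By \eqref{eq:image}, $d\varphi^a=-\sum_b\theta^a_b\wedge\varphi^b$, where the skew-Hermitian matrix $\theta$ is the connection matrix of $\cN$. Hence $\sum|\varphi^a|^2$ descends to the local leaf spaces. There it is K\"ahler, and its Levi-Civita connection pulls back to $\theta$. Since $\nabla R=0$, these leaf spaces are locally symmetric, with a common model $\Sigma$. Local holomorphic isometries of $\Sigma$ extend globally and $M$ is simply-connected, so the local projections continue to a map $\pi$. A Riemannian submersion from a complete manifold is a fiber bundle \cite{Hermann}. The fibers are connected because $\pi_1(\Sigma)=0$.
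\end{proof}

\begin{lemma}\label{lem:Liouville}
The torsion $T$ is parallel along the leaves of $\cK$.
\end{lemma}

\begin{proof}
The connection of $T'M$ is flat along a leaf. On the universal cover of the leaf, choose a parallel unitary frame adapted to $\cK\oplus\cN$. By \eqref{eq:B1} the components of $T$ are holomorphic, and they are bounded by assumption. A parallel section of $\cK$ is a holomorphic vector field of constant length on a complete manifold, so its complex orbits are entire curves. By Liouville's theorem the components of $T$ are constant on these curves, and hence on the leaf.
\end{proof}

For $X,Y\in\cN$ put
\[
A_X=T(X,\cdot)|_{\cK},\qquad F_{X\ov Y}=R_{X\ov Y}|_{\cK}.
\]
Then \eqref{eq:B1} gives
\begin{equation}\label{eq:AF}
(\nabla_{\ov Y}A)_X=-F_{X\ov Y}.
\end{equation}
Let $\{e_a\}$ be a unitary frame of $\cN$, and let $\mathcal P\subset\cN$ be a parallel subbundle. Define a $(1,0)$-form $\xi_{\mathcal P}$, vanishing on $\mathcal P^\perp$, by $\xi_{\mathcal P}(Y)=-\sum_a\tr(A_{e_a}F_{Y\ov e_a})$ for $Y\in\mathcal P$. Choose the frame adapted to $\mathcal P$. Since $F$ is parallel, \eqref{eq:AF} yields
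\begin{equation}\label{eq:xi}
\dv\xi_{\mathcal P}=\sum_{e_a\in\cN}\ \sum_{e_b\in\mathcal P}|F_{e_a\ov e_b}|^2 ,
\end{equation}
which is a constant. By Lemma \ref{lem:Liouville}, $\xi_{\mathcal P}$ is the pullback of a bounded form on $\Sigma$.

Write $\Sigma=\Sigma_c\times\C^k\times\Omega$, with $\Sigma_c$ of compact type and $\Omega$ of non-compact type.

\begin{lemma}\label{lem:compactfactor}
One has $k=0$, and $\Sigma_c$ is a de Rham factor of $M$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ correspond to $\Sigma_c\times\C^k$. On a slice $\Sigma_c\times\C^k\times\{z\}$ the bounded form $\xi_{\mathcal P}$ has constant divergence. Integrate over $\Sigma_c\times B_r$ and let $r\to\infty$; if $k=0$, integrate over $\Sigma_c$. The constant must vanish, so $F_{X\ov Y}=0$ for all $Y\in\mathcal P$. If $Y$ corresponds to a vector of $\C^k$, then $R_{X\ov Y}$ vanishes on $\cN$ as well. Thus $Y\in\cK\cap\cN=0$, which proves $k=0$.

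Now let $\sigma$ be the restriction of $T$ to $\mathcal P\otimes T'M$. By \eqref{eq:B1}, the vanishing of $F_{X\ov Y}$ and the K\"ahler symmetries on $\Sigma$, we have $\nabla_{\ov Y}\sigma=0$ for $Y\in\mathcal P$. The operator $\sum_{e_b\in\mathcal P}R_{e_b\ov e_b}$ is the positive Ricci operator of $\Sigma_c$ on $\mathcal P$, and it is zero on $\mathcal P^\perp$. The function $|\sigma|^2$ descends to $\Sigma$, and the Bochner formula gives $\Delta_{\Sigma_c}|\sigma|^2\ge c|\sigma|^2$ with $c>0$. So $\sigma=0$ by the maximum principle, and Lemma \ref{lem:split} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:cover}}\label{sec:cover}

By Lemma \ref{lem:compactfactor} we may assume that $M$ is simply-connected and $\Sigma=\Omega$. As $\Omega$ is contractible, the fibers of $\pi$ are simply-connected. Let $E_z$ be the space of parallel sections of $\cK$ along $\pi^{-1}(z)$. The curvature vanishes when one of its first two arguments is vertical. Therefore the $E_z$ form a Hermitian holomorphic bundle $E$ over $\Omega$, with parallel curvature $F$, and
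\[
T'M=\pi^*(T'\Omega\oplus E)
\]
as Hermitian holomorphic bundles. By Lemma \ref{lem:Liouville}, $T$ descends to a section of
\[
\mathbb T=\Lambda^2(T'\Omega\oplus E)^*\otimes E .
\]
Call a holomorphic vector field on $M$ {\em basic} if it is the pullback of a section of $T'\Omega\oplus E$. The formula
\begin{equation}\label{eq:bracket}
[W,W']=\nabla_WW'-\nabla_{W'}W-T(W,W')
\end{equation}
shows that the bracket of two basic fields is basic.

Realize $\Omega$ as a bounded convex domain containing $0$, with coordinates $z^i$. The space $\fg=E_0$ is a Lie algebra of complete holomorphic vector fields which trivializes the tangent bundle of the simply-connected fiber $\pi^{-1}(0)$. So this fiber is a complex Lie group $G$, and $\fg$ consists of its left-invariant fields.

Let $X_i$ be the horizontal lift of $\partial_i=\partial/\partial z^i$. It is basic. Send $(z,x)\in\Omega\times G$ to the endpoint of the horizontal lift of the ray $t\mapsto tz$, $0\le t\le 1$, that starts at $x$. The lift exists by completeness. It solves a holomorphic differential equation, so it depends holomorphically on $(z,x)$. We obtain a biholomorphism $\Omega\times G\cong M$. In these coordinates
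\[
X_i=\partial_i+Y_i\ \text{ with $Y_i$ vertical},\qquad \varepsilon:=\sum z^iX_i=\sum z^i\partial_i .
\]

The operators $Z\mapsto[X_i,Z]$ define a holomorphic connection on $E$. Extend an element of $E_0$ to a section $Z$ which is parallel along the rays for this connection. Then $[\varepsilon,Z]=0$, so $Z$ is independent of $z$ in the product coordinates. Hence $E=\Omega\times\fg$. Denote its metric by $h$.

Next, $[\varepsilon,X_i]=-X_i+B_i$, where $B_i=\sum_jz^j[X_j,X_i]$ is a section of $E$, that is, a holomorphic map $\Omega\to\fg$. In the product coordinates this reads $Y_i+\sum_jz^j\partial_jY_i=B_i$. Therefore
\[
Y_i(z)=\int_0^1B_i(tz)\,dt\in\fg .
\]
With $a=-\sum Y_i\,dz^i$ we get $\cN=\ker(\vartheta+a)$, and so $g=g_\Omega+|\vartheta+a|_h^2$.

Conversely, on $M(\Omega,G,a,h)$ the map $(d\pi,\vartheta+a)$ is a holomorphic isometry from the tangent bundle onto $\pi^*(T'\Omega\oplus(\Omega\times\fg))$. So the Chern connection and its curvature are pulled back from $\Omega$, and $d\pi$ is parallel. Hence $\nabla R=0$. This completes the proof of Theorem \ref{thm:cover}. \qed

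\smallskip
To recover the theorem of \cite{NZ2}, suppose that also $\nabla T=0$. Then $F=0$ by \eqref{eq:AF}. The holonomy algebra acts trivially on $\cK$, and it contains multiplication by $\sqrt{-1}$ on $\cN$. It annihilates $T$, so $T(\cN,\cdot)=0$ by \eqref{eq:image}. By Lemma \ref{lem:split} the universal cover is the product $\Sigma\times G$.

\section{Isometries in the compact case}\label{sec:isom}

Now let $M$ be a compact CLS manifold, with universal cover $\Sigma_c\times M_0$, where $M_0=M(\Omega,G,a,h)$. Let $\sS=\prod\sS_j$ be the identity component of the automorphism group of $\Omega=\prod\Omega_j$, and let $\fs=\Lie\sS$. Let $\cH$ be the group of holomorphic isometries of $M_0$ which induce an element of $\sS$ on $\Omega$. It contains $G$, acting by left translations.

Passing to a finite cover, we may assume that $\pi_1(M)$ maps into $\cH$. Its image $\Gamma$ is a cocompact lattice, because $\Sigma_c$ is compact. Consequently
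\begin{equation}\label{eq:unimod}
|\det\Ad\gamma|=1\quad\text{on }\Lie\cH,\ \text{ for all }\gamma\in\cH .
\end{equation}
Let $\cA$ be the Lie group of unitary, connection preserving automorphisms of $E$ which cover an element of $\sS$. It acts on the sections of $\mathbb T$.

\begin{lemma}\label{lem:A}
{\rm(a)} The map $\cA\to\sS$ is onto and has compact kernel. One has $\Lie\cA=\fc\oplus\tilde\fs$, where $\fc$ is the Lie algebra of the kernel, and $\tilde\fs$ is an $\Ad\cA$-invariant ideal mapped isomorphically onto $\fs$. For $W\in\fs$ the lift $\widetilde W\in\tilde\fs$ acts on sections of $\mathbb T$ by $\nabla_W-\nu_W$, with $\nu_W$ skew-Hermitian. If $W$ generates a transvection along a geodesic through $z$, then $\nu_W(z)=0$.

{\rm(b)} $G$ is normal in $\cH$, and $\cH/G$ is the stabilizer $\widehat L$ of $T$ in $\cA$.
\end{lemma}

\begin{proof}
(a) Trivialize $E$ by parallel transport along the geodesics issuing from $z$. The connection form is then an integral of $F$ evaluated on Jacobi fields. Since $F$ is parallel, this form is invariant under the geodesic symmetry at $z$. So the symmetry lifts to an element $s_z\in\cA$ which is the identity on $E_z$. The symmetries generate $\sS$, which gives surjectivity.

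The kernel consists of the parallel unitary endomorphisms of $E$. It is compact, and $\Ad\cA$ preserves the trace form on $\fc$. A Levi lift $\tilde\fs$ of $\fs$ has no compact factor, so it acts trivially on $\fc$. Hence $\tilde\fs$ is an ideal, and it is the only lift.

For a geodesic $c$ with $c(0)=z$, the elements $s_{c(t/2)}s_z$ form a one-parameter group which acts along $c$ by parallel transport. Its generator is reversed by $\Ad s_z$, while $\Ad s_z$ fixes $\fc$. So the generator lies in $\tilde\fs$.

(b) An element of $\cH$ preserves $\cK$, $\nabla$ and $T$, so it induces an element of $\widehat L$. If the latter is trivial, the isometry preserves every basic field. It is then determined by the image of one point, so it lies in $G$.

Conversely let $\psi\in\widehat L$ cover $\phi\in\sS$. By \eqref{eq:bracket}, $\psi$ preserves the brackets of basic fields. So on the manifold $\{(p,q)\in M_0\times M_0:\pi(q)=\phi(\pi(p))\}$ the vectors $(W(p),(\psi W)(q))$, with $W$ basic, span an involutive holomorphic distribution. Its leaves are complete. Up to a constant factor, they are locally isometric to $M_0$ under both projections. Since $M_0$ is simply-connected, each leaf is the graph of a holomorphic isometry inducing $\psi$.
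\end{proof}

Let $L\subset\sS$ be the image of $\widehat L$, and let $\fl=\Lie L$. By Lemma \ref{lem:A}, $L$ is closed. It is cocompact since it contains the image of $\Gamma$. Put
\[
u=-\log\det h,\qquad\text{so that}\qquad \partial\ov\partial u=\tr F .
\]

\begin{lemma}\label{lem:u}
The group $G$ is unimodular, $\eta=\partial u$, and for all $\gamma\in L$
\begin{equation}\label{eq:modular}
u\circ\gamma-u=-\log\big|\det(\Ad\gamma|_{\fl})\big| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ equal $\eta$ on $\cK$ and zero on $\cN$. By Lemma \ref{lem:Liouville}, $\dv\xi=0$, so \eqref{eq:div} gives $\xi=0$. For $Z\in\fg$ one has $\eta(Z)=\tr\operatorname{ad}Z$ by \eqref{eq:image} and \eqref{eq:bracket}. Thus $G$ is unimodular. Moreover $A_{X_i}Z=\nabla_{X_i}Z-[Y_i,Z]$, and taking the trace gives $\eta(X_i)=-\partial_i\log\det h$.

The volume form of $M_0$ is $e^{-u}\,dV_\Omega\,dx$, where $dx$ is a Haar measure of $G$. An element $\gamma\in\cH$ preserves it, and multiplies $dx$ by the modulus of the real determinant of $\Ad\gamma|_\fg$. So $u\circ\gamma-u=\log|\det_\R(\Ad\gamma|_\fg)|$. Now use \eqref{eq:unimod}, and note that $\Ad\gamma$ acts isometrically on the kernel of $\Lie\widehat L\to\fl$.
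\end{proof}

The next two propositions are the core of the proof. The first one determines $u$.

\begin{proposition}\label{prop:u}
There are Siegel realizations $D_j$ of the factors $\Omega_j$, and a set $I$ of indices, such that
\[
u=\mathrm{const}-\sum_{j\in I}\frac{n_j}{r_j}\log y_j .
\]
If $j\notin I$, then $F_{X\ov Y}=0$ for all $X$ and all $Y$ tangent to $\Omega_j$. If $j\in I$, then $L$ acts on $D_j$ through $P_j$, and $\fn_j\subset\fl$.
\end{proposition}

\begin{proof}
The normalizer $\mathsf Z$ of $\fl$ in $\sS$ is algebraic and contains $L$. By (G1) it contains an Iwasawa subgroup, and we use the corresponding Siegel realizations. In particular $\mathsf Z$ is transitive on $\Omega$. The character
\[
\chi(\gamma)=-\log|\det(\Ad\gamma|_\fl)|
\]
of $\mathsf Z$ vanishes on the compact stabilizers. So there is a smooth function $u_0$ on $\Omega$ with $u_0\circ\gamma=u_0+\chi(\gamma)$ for all $\gamma\in\mathsf Z$.

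By \eqref{eq:modular}, $u-u_0$ is $L$-invariant, so it attains its maximum and its minimum. Its Laplacian is constant, because $\tr F$ is parallel and $du_0$ is $\mathsf Z$-invariant. Hence $u-u_0$ is constant, and
\begin{equation}\label{eq:Zequiv}
u\circ\gamma=u+\chi(\gamma)\qquad\text{for all }\gamma\in\mathsf Z .
\end{equation}

Since $\tr F$ is parallel, there are constants $c_j$ such that $f=u+\sum c_j\log y_j$ is pluriharmonic. The Iwasawa subgroup changes $f$ by additive constants. Its commutator subgroup contains $\prod\sN_j$, so this group leaves $f$ invariant. On the set $v=0$ the function $f$ is pluriharmonic and independent of $\operatorname{Re}w$, hence affine in $\im w$. The dilations change it only by constants, so it is constant there. Every orbit of $\prod\sN_j$ meets $v=0$, and so $f$ is constant.

Let $\mathcal P_j\subset\cN$ correspond to $\Omega_j$. The component $\eta_j=-c_j\partial\log y_j$ of $\eta$ along $\mathcal P_j$ is defined on $M$. By \eqref{eq:div} and \eqref{eq:logy}, $c_jn_j=c_j^2r_j$. Thus $c_j$ is $0$ or $n_j/r_j$. Let $I=\{j:c_j\ne0\}$. If $j\notin I$, then $\eta_j=0$, and \eqref{eq:div} gives $\int_M\dv\xi_{\mathcal P_j}=0$. The assertion on $F$ follows from \eqref{eq:xi}.

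Let $j\in I$. The group $L$ preserves $du$, hence $d\log y_j$. The stabilizer of this form in $\sS_j$ contains the maximal subgroup $P_j$, and it does not contain the geodesic symmetries. So it equals $P_j$.

Finally, the dilation $m_\lambda$ of $D_j$ normalizes $\fl$, and $\det(\Ad m_\lambda|_\fl)=\lambda^{n_j}$ by \eqref{eq:Zequiv}. Now $\fl$ lies in $\Lie P_j\oplus\bigoplus_{k\neq j}\Lie\sS_k$. Take $\lambda>1$. By (S1), the eigenvalues of $\Ad m_\lambda$ on this larger space exceed $1$ on $\fn_j$ and equal $1$ elsewhere, and their product is already $\lambda^{n_j}$. Therefore $\fn_j\subset\fl$.
\end{proof}

Write $\Omega=D\times\Omega'$ with $D=\prod_{j\in I}D_j$, and let $\sS'$ be the factor of $\sS$ acting on $\Omega'$. Let $P,\sM,\sN,Q$ be the products over $j\in I$ of the groups in (S1) and (S3), and let $\fp,\fn,\fq$ be the Lie algebras of $P,\sN,Q$. Then $L\subset P\times\sS'$.

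The image of $\Gamma$ is cocompact in $P\times\sS'$. So a simultaneous dilation $m_\lambda$ of all the $D_j$ differs from the image of an element of $\Gamma$ by an element of a fixed compact subset of $P\times\sS'$. Taking $\lambda$ large, we find
\begin{equation}\label{eq:expand}
\gamma_0\in\Gamma\ \text{ such that all eigenvalues of }\Ad\gamma_0|_\fn\text{ have modulus}>1 .
\end{equation}

The second proposition produces isometries from the boundedness of the torsion.

\begin{proposition}\label{prop:Q}
The lift $\tilde\fq\subset\tilde\fs$ of $\fq$ is contained in $\Lie\widehat L$. In particular $Q\subset L$, and each submanifold $D\times\{z'\}\times G$ of $M_0$ is an orbit of a group of holomorphic isometries.
\end{proposition}

\begin{proof}
The preimage of $\fn$ in $\Lie\widehat L$ is an $\Ad\gamma_0$-invariant subspace of $\fc\oplus\tilde\fn$, and it maps onto $\fn$. The eigenvalues of $\Ad\gamma_0$ on $\fc$ have modulus one. So by \eqref{eq:expand} this subspace contains $\tilde\fn$. In other words, $T$ is $\tilde\fn$-invariant.

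Let $H\in\fq$ generate a transvection along a geodesic of the cone through the base point $o\in D$. Put $T_t=\exp(t\widetilde H)^*T$. These sections of $\mathbb T$ are uniformly bounded. They are $\tilde\fn$-invariant, since $\widetilde H$ normalizes $\tilde\fn$. By \eqref{eq:B1}, $\ov\partial T$ is expressed by the curvature, which is $\cA$-invariant. Hence $\ov\partial T_t=\ov\partial T$.

Fix $z'\in\Omega'$, and put $p=(o,z')$ and $f(t)=T_t(p)$. The vector $JH(p)$ is the value at $p$ of a real translation $W\in\fn$. By Lemma \ref{lem:A}(a), at the point $p$ we have
\[
f'(t)=\nabla_HT_t,\qquad \nabla_{JH}T_t=\nu_W(p)f(t).
\]
Also $(\nabla_H+\ii\nabla_{JH})T_t$ is a component of $\ov\partial T_t$, so its value $c$ at $p$ does not depend on $t$. Therefore
\[
f'=c-\ii\nu_W(p)f .
\]
The operator $\ii\nu_W(p)$ is Hermitian, so it is diagonalizable with real eigenvalues. A solution which is bounded on all of $\R$ is thus constant.

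It follows that $T_t-T$ is a holomorphic, $\tilde\fn$-invariant section which vanishes at $p$. So it vanishes on the orbit $\sN\cdot p$. For each fixed $v$, this orbit meets the corresponding tube in a totally real affine subspace of maximal dimension. Hence $T_t=T$ on $D\times\{z'\}$. As $z'$ is arbitrary, $\widetilde H\in\Lie\widehat L$. These elements and $\tilde\fn$ generate $\tilde\fq$. The last assertion follows from (S3) and Lemma \ref{lem:A}(b).
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:balanced}}\label{sec:main}

We keep the notation of \S\ref{sec:isom}. Part (iii) of the theorem will come from the following lemma. Let $\fu$ be the nilradical of $\Lie\cH$.

\begin{lemma}\label{lem:lattice}
The group $\Ad\Gamma$ preserves a lattice in $\fu$ whose rational span is a Lie algebra over $\Q$. The image of $\fu$ in $\fl$ contains $\fn$.
\end{lemma}

\begin{proof}
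Let $C$ be the largest compact connected semisimple normal subgroup of the identity component $\cH^0$. The group $\cH^0/C$ satisfies the hypothesis of (G3), and the Lie algebra of its nilradical is $\fu$. The image of $\Gamma\cap\cH^0$ is a lattice in $\cH^0/C$, normalized by $\Gamma$. By (G3) it meets the nilradical in a lattice. Lift this lattice to the universal cover of the nilradical and take the integral span of its logarithms. By Malcev's theory \cite[Ch.~II]{Rag} this is a lattice in $\fu$ with the required properties.

Let $\mathfrak r$ be the radical of $\Lie\cH$. It maps onto the radical of $\fl$, which contains $\fn$. The nilradical $\fu$ is the common kernel of the finitely many weights of $\mathfrak r$ in the complexified adjoint representation. The automorphism $\Ad\gamma_0$ permutes these weights, so it has finite order on $\mathfrak r/\fu$. By \eqref{eq:expand}, $\fn$ must lie in the image of $\fu$.
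\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Let $L'$ be the projection of $L$ to $\sS'$, with Lie algebra $\fl'$. It is cocompact. It is also closed, because $Q\subset L\subset P\times\sS'$ and $P/Q$ is compact.

We claim that $L'$ is unimodular. For $\gamma\in L$, the action of $\Ad\gamma$ on $\fp/\fq$ factors through a compact group, and $\fq\subset\fl\cap\fp$. Hence
\[
|\det(\Ad\gamma|_{\fl\cap\fp})|=|\det(\Ad\gamma|_{\fp})|=|\det(\Ad\gamma|_{\fn})|=e^{u-u\circ\gamma}.
\]
The last equality holds because both sides are positive characters of $P$, and they agree on the dilations of each factor. Comparing with \eqref{eq:modular}, we get $|\det(\Ad\gamma|_{\fl'})|=1$, as claimed.

By (G2), $\fl'$ is an ideal. So we can write $\Omega'=\Omega_1\times\Omega_2$ in such a way that $\fl'=\fs_2$ is the Lie algebra of the automorphism group of $\Omega_2$, while $L'$ acts on $\Omega_1$ through a discrete group.

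We next split off $\Omega_2$. A Levi lift of $\fs_2$ to $\fl/\fq\subset(\fp/\fq)\oplus\fs_2$ has trivial component in the compact algebra $\fp/\fq$. Thus $\fs_2\subset\fl$. Lift $\fs_2$ further to a subalgebra of $\Lie\widehat L$. By Proposition \ref{prop:u}, $E$ is flat along each slice parallel to $\Omega_2$. The lift acts on the parallel sections over such a slice by skew-Hermitian maps, hence trivially. So for every $z\in\Omega$ some element of $\Lie\widehat L$ fixes $z$, acts as $\sqrt{-1}$ on $T'_z\Omega_2$, and acts as zero on $E_z$ and on the other factors. This element annihilates $T$. Therefore $T(X,\cdot)=0$ for all $X\in\cN$ tangent to $\Omega_2$, and $\Omega_2$ is a de Rham factor by Lemma \ref{lem:split}.

Put $Y=\Sigma_c\times\Omega_2$, and restrict $a$ and $h$ to a slice $\Omega_1\times D$. This gives the stated form of the universal cover. The group $G$ is unimodular by Lemma \ref{lem:u}, and (ii) is Proposition \ref{prop:u}.

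The image $\Lambda$ of $\Gamma$ in the automorphism group of $\Omega_1$ is discrete and cocompact. By Selberg's lemma it is torsion-free after a further finite cover. The map $M\to\Lambda\backslash\Omega_1$ is then a proper holomorphic submersion whose horizontal distribution is holomorphic. Lifting rays as in \S\ref{sec:cover} shows that it is locally trivial. A fiber is covered by $Y\times M(D,G,a,h)$, with $a$ and $h$ restricted to a slice. This space is CLS by Theorem \ref{thm:cover}, and homogeneous by Proposition \ref{prop:Q}. So (i) holds.

The action on $D_j$ is affine by Proposition \ref{prop:u}. The linear part of $\gamma\in\Gamma$ on $V_j$ is the restriction of $\Ad\gamma$ to the real translations in $\fn_j$. By Lemma \ref{lem:lattice}, its eigenvalues are among those of an invertible integer matrix with integer inverse. This proves (iii).
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:balanced}}]
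(a) Since $\eta=\partial u$, the metric is balanced exactly when $D$ is a point. By \eqref{eq:B1} and \eqref{eq:AF}, it is Chern K\"ahler-like exactly when $F=0$. By Proposition \ref{prop:u} this too means that $D$ is a point.

If $D$ is not a point, then $\ii\partial\ov\partial u=-\ii d\eta$ is an exact, non-negative, non-zero $(1,1)$-form on $M$. Its integral against the $(n-1)$-st power of a balanced metric would be both zero and positive, so no such metric exists. If $D$ is a point, the fibers are covered by $Y\times G$ with a left-invariant metric on $G$, so they are CAS.

(b) If $M$ admits a K\"ahler form $\omega_0$, then $g$ is Chern K\"ahler-like by (a). We now argue as in \cite{GZ}. For such a metric $\ii\partial\ov\partial\omega=\sum_k\tau^k\wedge\ov{\tau^k}$, where the $\tau^k$ are the torsion $2$-forms \cite{YZ}. Integrating against $\omega_0^{n-2}$ gives $T=0$. If $\pi_1(M)$ is finite, the universal cover is compact, so it equals $\Sigma_c$.

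(c) On $\cN$, the second and third Ricci curvatures equal the Ricci curvature of $\Sigma$, which is non-degenerate. The first one equals $\operatorname{Ric}_\Sigma+\tr F$. This is positive on $\Sigma_c$. On $\Omega_j$ it is $(p_j-c_j)\,\partial\ov\partial\log y_j$, which is negative since $c_j\le n_j/r_j<p_j$. In each case the vanishing forces $\cN=0$, that is, $R=0$.
\end{proof}

\section{Examples and a discussion in low dimensions}\label{sec:examples}

The first example shows that the base in Theorem \ref{thm:main} cannot be dispensed with.

\begin{example}
The Iwasawa threefold has the holomorphic coframe $dx$, $dy$, $dz-x\,dy$, and it fibers through $x$ over an elliptic curve. Pull this fibration back by a branched cover $f$ from a curve $B$ of genus at least two, with hyperbolic metric $g_B$. On the resulting compact threefold put
\[
g=g_B+|dy|^2+|dz-x\,dy|^2 .
\]
The tangent bundle is the orthogonal holomorphic sum of the pullback of $T'B$ and a flat bundle, so $g$ is CLS. Here $|T|^2$ is a non-zero multiple of $|df|^2$, which is not constant. Thus $g$ is not locally homogeneous.
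\end{example}

\begin{example}
Let $K$ be a number field with real embeddings $\sigma_1,\dots,\sigma_s$, and with pairs of complex embeddings represented by $\sigma_{s+1},\dots,\sigma_{s+t}$, where $s,t\ge1$. Let $U$ be a group of totally positive units which $(\log\sigma_1,\dots,\log\sigma_s)$ maps isomorphically onto a lattice in $\R^s$. The Oeljeklaus-Toma manifold \cite{OT} is the quotient of $\HH^s\times\C^t$ by $\mathcal O_K\rtimes U$. There are real numbers $b_{kj}$ with $|\sigma_{s+k}|^2\prod_j\sigma_j^{\,b_{kj}}=1$ on $U$. The familiar invariant metric
\[
\sum_{j}\frac{|dw_j|^2}{y_j^2}+\sum_k\Big(\prod_jy_j^{\,b_{kj}}\Big)|d\zeta_k|^2
\]
is one of our models, so it is CLS. For $s=t=1$ it is \eqref{eq:Tricerri}.
\end{example}

\begin{example}\label{ex:ball}
Let $K$ be a cubic field with one real embedding $\sigma_1$ and a complex embedding $\sigma_2$. Let $\epsilon$ be a unit with $\sigma_1(\epsilon)>1$. Write $\mathsf H$ for the Heisenberg group of dimension $2m+1$, defined over $\mathbb Z$. The unit $\epsilon$ acts on it with weight one on the first $2m$ coordinates and weight two on the center.

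Let $D$ be the Siegel realization $\{y=\im w-|v|^2>0\}$ of the ball in $\C^{m+1}$, so that $\sN=\mathsf H(\R)$. Let $G=\mathsf H(\C)$. The group $\mathsf H(\mathcal O_K)$ is a cocompact lattice in $\sN\times G$. Hence $\mathsf H(\mathcal O_K)\rtimes\langle\epsilon\rangle$ acts freely, properly and cocompactly on $D\times G$. The unit $\epsilon$ multiplies $y$ by $\sigma_1(\epsilon)^2=|\sigma_2(\epsilon)|^{-4}$.

Let $\vartheta_1,\dots,\vartheta_{2m}$ and $\vartheta_0$ be left-invariant forms on $G$ of weights one and two respectively. Then
\[
g_D+y^{1/2}\sum_{k=1}^{2m}|\vartheta_k|^2+y\,|\vartheta_0|^2
\]
descends to a CLS metric on the compact quotient. Note that $\det h=y^{m+1}$, as Theorem \ref{thm:main} predicts. Several number-theoretic variants of the construction in \cite{OT} are known, see for instance \cite{MO}, and we do not claim that the underlying complex manifolds are new.
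\end{example}

\begin{proof}[{\bf Proof of Theorem \ref{thm:OT}}]
We use the notation of \S\ref{sec:isom}. Now $G=\C$ and $h=e^{-u}$, and $D$ is not a point. The group $\cH$ acts on $G$ by conjugation through a character $\mu:\widehat L\to\C^*$, and
\[
\gamma^*(d\zeta+a)=\mu(\gamma)(d\zeta+a),\qquad|\mu(\gamma)|^2=e^{u\circ\gamma-u}.
\]

{\em Step 1: $da=0$.} By Proposition \ref{prop:Q}, $\tilde\fn$ lies in the derived algebra of $\Lie\widehat L$, so $\mu$ is trivial on it. Hence the holomorphic form $da$ is invariant under the real translations, and its coefficients do not depend on $w$. Let $\lambda>1$. The dilation $m_\lambda$ multiplies each term of the Taylor expansion of $da$ in $v$ by a factor $\lambda^k$ with $k\ge0$. On the other hand it multiplies $da$ by a number of modulus $\lambda^{-\dim D/2}<1$. So $da=0$.

Replacing $\zeta$ by $\zeta+\int a$, we may assume that $a=0$. Then $\Omega'$ splits off, and we put $Y=\Sigma_c\times\Omega'$. We also see that
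\[
\cH=\sS'\times\big((\sN\times\C)\rtimes(\sM\times\mathsf U(1))\big),\qquad\fu=\fn\oplus\C .
\]

{\em Step 2: $D=\HH^s$.} By Lemma \ref{lem:lattice}, $\Gamma$ acts with determinant $\pm1$ on every invariant rational subspace or quotient of $\fu$. The subspace $[\fu,\fu]=[\fn,\fn]$ is rational, and $\gamma_0$ expands it. So it is zero. Thus all $V'_j$ vanish, and $\sM$ acts faithfully on $\fn$.

The fixed space of $[\Gamma,\Gamma]$ in $\fu$ is rational and invariant, and it contains $\C$. The quotient of $\fu$ by it is expanded by $\gamma_0$, so it is zero. Hence the image $U$ of $\Gamma$ in $GL(\fu)$ is abelian. The closure of its projection to $\sM$ is abelian and cocompact. By (G2), $\sM$ has no non-compact simple factor. This means that every cone $\mathcal C_j$ has rank one. So $D=\HH^s$, and $h$ is a multiple of $y_1\cdots y_s$.

{\em Step 3: the number field.} The group $U$ acts on $\fu=\R^s\oplus\C$ by characters $\lambda_1,\dots,\lambda_s>0$ and $\mu$, with $|\mu|^2\prod\lambda_j=1$. The functions $\log\lambda_j$ are linearly independent on $U$, by cocompactness. So an invariant subspace is the sum of the axes of $\R^s$ indexed by some set $I'$, and of a real subspace of $\C$ of some dimension $d$. If it is rational, then
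\[
\sum_{j\in I'}\log\lambda_j=\frac d2\sum_{j=1}^s\log\lambda_j ,
\]
and so it is $0$ or $\fu$. Thus $U$ acts irreducibly on $\fu_\Q$. Therefore $K=\Q[U]$ is a field, and $\fu_\Q$ is one-dimensional over $K$. The distinct embeddings of $K$ are $\lambda_1,\dots,\lambda_s,\mu,\ov\mu$. So $K$ has $s$ real places and one complex place. By Dirichlet's theorem and cocompactness, $U$ has finite index in the group of totally positive units.

Suppose now that $Y$ is a point. Then $\Gamma=\pi_1(M)$ consists of affine maps, and its translations form a lattice $\mathfrak m$ in $\fu$. Conjugating by a translation, we may assume that $\gamma_0$ is linear, given by some $\epsilon_0\in U$ with $\epsilon_0\neq1$. If $\gamma\in\Gamma$ has translation part $c$, the commutator of $\gamma_0$ and $\gamma$ is the translation by $(\epsilon_0-1)c$. So $\Gamma$ permutes the finite set $(\epsilon_0-1)^{-1}\mathfrak m/\mathfrak m$. The stabilizer of $0$ is $\mathfrak m\rtimes U'$, with $U'$ of finite index in $U$.

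Choose $x\in\fu_\Q$ with positive coordinates in $\R^s$ and with $\mathcal O_Kx\subset\mathfrak m$. Then $\mathcal O_Kx\rtimes U'$ has finite index in $\Gamma$. After dividing the coordinates by those of $x$, it becomes the group defining an Oeljeklaus-Toma manifold.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:low}}]
A balanced surface is K\"ahler. So for a non-K\"ahler CLS surface both $D$ and $G$ have positive dimension, and Theorem \ref{thm:OT} applies with $s=1$.

Let $n=3$, with $g$ neither K\"ahler nor Chern flat. Suppose first that $g$ is balanced. Then $Y$ is a point, since otherwise the complementary factor would be balanced of dimension at most two. So $G$ has dimension one or two, and it is abelian because it is unimodular. This is case (1). If $g$ is not balanced and $\dim G=1$, Theorem \ref{thm:OT} gives (2) or (3).

There remains the case $\Omega=\HH$, $G=\C^2$. Here $a$ is exact, so we may assume that $a=0$. Then $\widehat L$ acts on $E=\HH\times\C^2$ by constant matrices. By Proposition \ref{prop:Q}, $\Lie\widehat L$ contains the lifts $\widetilde H$ of the dilation and $\widetilde W$ of the translation. Their bracket is $\pm\widetilde W$, so the matrix of $\widetilde W$ is nilpotent, and $\fu=\R\widetilde W\oplus\C^2$.

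Suppose that this matrix is not zero. Its image is the rational complex line $[\fu,\fu]$, so $\gamma_0$ acts there by some $\beta$ with $|\beta|=1$. Let $\lambda>1$ be the eigenvalue of $\gamma_0$ on $\fn$. Then $\gamma_0$ acts on $\C^2/[\fu,\fu]$ by $\beta/\lambda$. So its determinant on $\fu$ is $1/\lambda$, contradicting Lemma \ref{lem:lattice}.

Hence $h$ depends only on $y$. Along the imaginary axis the connection form is $\frac12h^{-1}h_y\,dy$, and $\exp(t\widetilde H)$ acts by parallel transport. So $yh^{-1}h_y$ is a constant matrix, and it is self-adjoint for $h(1)$. Diagonalizing it and using $\det h=\mathrm{const}\cdot y$, we obtain (4).
\end{proof}

\section{The Strominger connection}\label{sec:Bismut}

In this last section $\nabla$ and $R$ denote the Strominger connection and its curvature, $H$ is its torsion $3$-form, and all vectors are real.

\begin{proof}[{\bf Proof of Theorem \ref{thm:Bismut}}]
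Compare $R$ with the Riemannian curvature. The terms quadratic in $H$ are symmetric in pairs, and one gets the standard identity
\begin{align*}
2\big(R(x,y,z,w)-R(z,w,x,y)\big)={}&(\nabla_xH)(y,z,w)-(\nabla_yH)(x,z,w)\\
&-(\nabla_zH)(w,x,y)+(\nabla_wH)(z,x,y).
\end{align*}
Let $x$ be the velocity of a geodesic, let $y,w$ be parallel along it, and take $z=x$. The left side is constant, and the right side is $2\frac{d}{dt}H(y,x,w)$. Since $H$ is bounded, both sides vanish. So $\Psi=\nabla H$ is a $4$-form. The same identity then shows that $R$ is symmetric in pairs.

Let $\mathfrak h$ be the parallel bundle spanned by the operators $R_{xy}$. The second Bianchi identity says that the cyclic sum of $R_{H(x,y)\,z}$ is zero. By pair symmetry this means that $A\cdot H=0$ for all $A\in\mathfrak h$. Differentiating, we get $A\cdot\iota_x\Psi=0$ for all $x$. From $\Psi=\frac14\sum e^i\wedge\iota_{e_i}\Psi$ it follows that $A\cdot\Psi=\frac14A\cdot\Psi$. Thus $A\cdot\Psi=0$, and therefore $\iota_{Ax}\Psi=0$. So $\Psi$ is determined by its restriction to the common kernel $\mathcal V$ of $\mathfrak h$.

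The distribution $\mathcal V$ is parallel and $J$-invariant. Since $\mathfrak h$ annihilates $H$, we have $H(\mathcal V,\mathcal V)\subset\mathcal V$. Hence $\mathcal V$ is integrable. Its leaves are complex submanifolds, on which $\nabla$ restricts to their own Strominger connection, and this connection is flat. A flat Strominger connection has parallel torsion \cite{WYZ,ZZ}. So $\Psi$ vanishes on $\mathcal V$, and $\nabla H=0$.
\end{proof}

\end{document}
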